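\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}^3}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\CFK}{\mathit{CFK}}
\newcommand{\CFL}{\mathit{CFL}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\Spinc}{\mathrm{Spin}^c}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator*{\hocolim}{hocolim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
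\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\title{Knot Floer complexes up to acyclic summands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
This paper determines which finite bifiltered complexes are, up to an acyclic summand, the knot Floer complex $\CFK_{\F[U,V]}(K)$ of a knot in $S^3$. The only conditions are the evident ones on homology and symmetry. As an application, every symmetric staircase is locally equivalent to the complex of a knot.
\end{abstract}
\maketitle

\section{Introduction}
Knot Floer homology \cite{OSknot,Ras} assigns to a knot $K\subset S^3$ a bigraded chain complex $\CFK(K)$ over $R=\F[U,V]$, where $\F=\Z/2\Z$. This complex is \emph{knot-like}, meaning that it has the homology of the unknot once $U$ or $V$ is inverted. It is also symmetric under exchanging $U$ and $V$. The geography question of Hedden and Watson \cite{HW} asks which complexes with these two properties come from knots.

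The algebraic side of the question is understood in width $1$ by Petkova \cite{Pet}, and in width $2$ and modulo $UV$ by Popovi\'c \cite{Pwidth,Plink,Palg}. On the topological side, some symmetric knot-like complexes are known not to occur \cite{HW,Sato}. Those obstructions concern the whole homotopy type. Concordance invariants such as $\tau$, $\varepsilon$, $\Upsilon$, $V_s$ and $\varphi_j$ depend only on the \emph{local equivalence class}, which is the complex up to acyclic summands \cite{Hom}. The realization problem for these classes is discussed in \cite[Section 11]{DHST}.

\vspace{1em}

In this paper we solve that problem over the full ring $\F[U,V]$ for all \emph{planar} complexes (Def.~\ref{def:planar}). These are the complexes that can be drawn in the usual way, as a finite collection of dots and arrows in the $(i,j)$-plane. Their width is arbitrary.

\begin{theorem}\label{thm:main}
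Let $C$ be a planar knot-like complex over $\F[U,V]$. There are a knot $K\subset S^3$ and an acyclic complex $A$ with
\[\CFK(K)\simeq C\oplus A\]
if and only if $C$ is locally equivalent to its conjugate.
\end{theorem}

We point out three consequences. First, any combination of values of the concordance invariants above that is attained by a symmetric planar knot-like complex is attained by a knot.

Secondly, the obstructions of \cite{HW,Sato} disappear under local equivalence. Hedden and Watson showed that a staircase whose first step is longer than $1$ is not a knot Floer complex. Sato showed the same for his genus one complexes $C^n$ with $n\ge2$.

\begin{corollary}\label{cor:stair}
Every symmetric staircase, and each of Sato's complexes $C^n$, is locally equivalent to the complex of a knot in $S^3$.
\end{corollary}

Thirdly, $C$ may have acyclic summands of its own. Popovi\'c realized all local systems of width $2$ except one, which he calls the special shape. He also recalled the question of whether simultaneously simplified bases always exist \cite[Question 1.2]{Pwidth}.

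\begin{corollary}\label{cor:acyclic}
Every planar acyclic complex, including the special shape, is a direct summand of $\CFK(K)$ for some $K\subset S^3$. There is a knot whose complex has no basis that is both horizontally and vertically simplified.
\end{corollary}

Earlier realization results mostly compute the complexes of particular families, such as cables and other satellites \cite{HWcable,CZZ,Pwidth}. The closest general result we know is due to Cheng, Li and Wang \cite{CLW}. They find simplicial chain complexes as summands of the fully blocked grid complex, where $U=V=0$.

\vspace{1em}

Our method is different. The main tool is Proposition~\ref{prop:clasp}. It says that repeatedly clasping two components of a link hides the part of the link surgery complex that involves both. This lets us realize homotopy colimits of cobordism maps, and we assemble $C$ as such a colimit from four basic cobordisms. Since $U$ and $V$ must be treated separately, the assembly takes place in a single $\Spinc$ structure of a connected sum of copies of $\RP$. The same tool then carries the knot to $S^3$ and discards the other $\Spinc$ structures.

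\section{Background}
Complexes are free over $R$ and graded by $(\gr_U,\gr_V)$, with $\gr(U)=(-2,0)$, $\gr(V)=(0,-2)$ and $\gr(\partial)=(-1,-1)$. They are finitely generated, except for the surgery complexes below. Maps preserve gradings unless we say otherwise. We work in the derived category, and all cubes and maps of cubes are homotopy coherent. We write $\fib$ for the desuspended mapping cone and $U^aV^bC$ for $C$ with gradings shifted by $(-2a,-2b)$.

\begin{definition}
A complex $C$ is \emph{knot-like} if $U^{-1}C\simeq U^{-1}R$ and $V^{-1}C\simeq V^{-1}R$ as bigraded complexes. It is \emph{acyclic} if both localizations are contractible, or equivalently if some powers of $U$ and of $V$ are null-homotopic on $C$. A map is \emph{local} if it is an equivalence after inverting $UV$. We write $C\le D$ if there is a local map $C\to D$, and call $C$ and $D$ \emph{locally equivalent} if $C\le D\le C$. The \emph{conjugate} of $C$ is obtained by exchanging $U$ with $V$ and $\gr_U$ with $\gr_V$.
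\end{definition}

For grading reasons, a local map between knot-like complexes has an acyclic cone.

\begin{definition}\label{def:planar}
A complex is \emph{planar} if it has a homogeneous basis and an integer valued function $h$ on that basis such that $h\equiv\gr_U\equiv\gr_V \pmod 2$ and every arrow lowers $h$ by $1$. A generator is drawn at $(i,j)=\frac12(h-\gr_U,\,h-\gr_V)$.
\end{definition}

Thus a planar complex amounts to a finite $\Z^2$-filtered complex over $\F$ with homological grading $h$. Tensor products of planar complexes are planar.

\begin{definition}
A \emph{datum} $(Y,K,J)$ consists of a rational homology sphere $Y$, an oriented knot $K\subset Y$, and a framed link $J\subset Y\setminus K$ whose $2$-handle cobordism $W\colon Y\to Y'$ is negative definite. We call $Y'$ the \emph{top}. For a set $S$ of components of $J$, let $J_S$ be the corresponding sublink, $Y_S$ the surgery on it, and $W_S\colon Y_S\to Y'$ the rest of $W$.
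\end{definition}

Each $Y_S$ is a rational homology sphere containing a copy of $K$. For $\fs\in\Spinc(W)$, the annulus $\Sigma=K\times[0,1]$ induces a map
\[F_\fs\colon\CFK(Y,K,\fs|_Y)\to\CFK(Y',K,\fs|_{Y'}).\]
Setting $V=1$ gives the Ozsv\'ath--Szab\'o map of $\fs$, and setting $U=1$ gives that of $\fs-\mathrm{PD}[\Sigma]$ \cite{Zlink}. This determines the bidegree of $F_\fs$, and shows that it is local once its source is shifted \cite{OSabs}. Counting holomorphic polygons extends these maps to a cube
\[D_\fs(S)=\CFK(Y_S,K,\fs|_{Y_S}).\]
Turning $W$ around gives a datum on $-Y'$. The same polygons are counted, so its cubes are dual to the cubes $D_\fs$.

Our main input is the link surgery formula \cite{OSint,MO}, in the generality established by Zemke \cite{Zgen,Zbord}. The link Floer complex $\CFL$ has variables $u_i,v_i$ for the component $J_i$.

\begin{theorem}[\cite{MO,Zgen,Zbord}]\label{thm:surgery}
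A datum has a complex $X=\bigoplus_S A_S$, in which each $X_S=\bigoplus_{S'\subset S}A_{S'}$ is a subcomplex, with the following properties.
\begin{enumerate}
\item $X_S\simeq\bigoplus_{\fu\in\Spinc(W_S)}\CFK(Y_S,K,\fu|_{Y_S})$, graded so that the maps $F_\fu$ preserve gradings. In particular $X\simeq\CFK(Y',K)$. The inclusions are the cobordism maps, in the sense that the summands determined by $\fs\in\Spinc(W)$ form a map of cubes $D_\fs(S)\to X_S$.
\item The subquotient $A_S$ is equivalent to $\CFL(Y,K\cup J_S)[x_i^{\pm1}: i\notin S]$.
\item The cube of a connected sum of data, taken along $K$, is the tensor product over $R$ of their cubes.
\item Let $c_1,\dots,c_r$ be a $(-1)$-framed unlink whose components are null-homologous in the complement of a datum $(Y,K^+,J^+)$. Suppose that blowing it down gives $(Y,K,J)$. Each $\bk\in\Z^r$ gives a map of cubes $\psi_\bk\colon X^+\to X$ lowering both gradings by $\sum k_j(k_j+1)$. On each $X_S$ and each $A_S$, it induces the map of the handles $c_j$ in the $\Spinc$ structure with Chern numbers $2k_j+1$.
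\end{enumerate}
\end{theorem}

Here is how to find this in the references. Theorem 1.1 of \cite{Zgen} expresses a surgery curve as a mapping cone of two meridional curves with local systems. Applying it to the components of $J$, and not to $K$, gives a twisted complex $\boldsymbol\beta$ with $X=\mathit{CF}(\boldsymbol\alpha,\boldsymbol\beta)$. This yields (1) and (2); compare \cite[Section 14]{MO}. Part (3) is the connected sum formula of \cite{Zbord} on the face where $K$ is not surgered. For (4), place the $c_j$ in the $\alpha$-handlebody. Their triangle map extends to the twisted complex by the $A_\infty$ relations. The completions in these papers are not needed here, since each bidegree is finite dimensional by the proof of Observation~\ref{obs:ghost}.

\section{Preliminary observations}
Let $\fm^n$ denote the staircase $\CFK(T_{2,2n+1})$. It is the free resolution of the ideal $(U,V)^n$.

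\begin{observation}\label{obs:stair}
Let $D$ be knot-like and let $n$ be large. For all $a,b\ge0$ there is exactly one nonzero homotopy class of maps $U^aV^b\fm^n\to D$, and exactly one of maps $U^aV^bD\to(\fm^n)^*$. Both are local.
\end{observation}
\begin{proof}
The torsion submodule of $H_*(D)$ is finite dimensional, and the quotient is an ideal containing powers of $U$ and of $V$. So $H_*(D)$ agrees with $R$ wherever $\gr_U+\gr_V$ is very negative. All generators of $U^aV^b\fm^n$ lie in this range. The homology there vanishes in odd gradings, so a map is determined by the classes of the images of the even generators. These must be all zero or all nonzero. The second claim is dual to the first.
\end{proof}

Call a complex \emph{torsion} if some power of $UV$ is null-homotopic on it.

\begin{observation}\label{obs:ghost}
Let $T$ be torsion, and let $\fa$ be the ideal generated by $u_i,v_i$ for $i\in S$. For every $R$-linear chain map $\phi\colon A_S\to T$, of any bidegree, there is $n$ such that $\phi\chi\simeq0$ whenever the chain map $\chi$ has image in $\fa^nA_S$. If $T$ is acyclic, we may add $U$ and $V$ to $\fa$. The same holds for a direct sum of copies of $A_S$ whose shifts in both gradings tend to $-\infty$.
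\end{observation}
\begin{proof}
An $R$-basis of $A_S$ consists of the elements $u^pv^qx^r\mathbf y$, where $\mathbf y$ is one of finitely many Heegaard generators. After the $v_i$ are inverted, such an element lies in the summand of $X_\emptyset$ of some $\fs\in\Spinc(W)$. It is determined by $\mathbf y$, $p$ and $\fs$. Up to a bounded error, its two gradings are
\[\tfrac14c_1(\fs)^2-2|p|\qquad\text{and}\qquad\tfrac14c_1(\fs-\mathrm{PD}[\Sigma])^2-2|p|.\]
As $W$ is negative definite, only finitely many basis elements have either grading above a given bound. So both gradings are very negative on $\fa^nA_S$ for large $n$.

For large $N$, the map $T\to T/(UV)^N$ has a left inverse in the derived category. Its target vanishes where both gradings are very negative, which proves the first claim. If $T$ is acyclic, use $T/(U^N,V^N)$ instead. Direct sums are handled by the same count.
\end{proof}

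By a spectrum we mean a formal desuspension of a finite based CW complex. Let $\Sph(i,j)$ be the $\Z^2$-filtered spectrum that is the sphere spectrum $\Sph$ at levels $\ge(i,j)$ and zero elsewhere. A \emph{bifiltered spectrum} is one built from finitely many suspensions of these. Taking chains over $\F$ and summing over all levels gives an exact functor $E\mapsto R[E]$ with $R[\Sph(i,j)]=U^iV^jR$.

\begin{observation}\label{obs:cells}
Let $T$ be planar, and let $t\colon R\to T$ be a map such that $t(1)$ involves only generators with $h=0$. Then $t$ is induced by a map of bifiltered spectra $\Sph(0,0)\to E$.
\end{observation}
\begin{proof}
Order the generators by $i$ and then by $h$, so that initial segments span subcomplexes. Filter these subcomplexes by $j$. We lift them one generator at a time to $j$-filtered spectra, keeping each lift in the normal form of Barannikov \cite{Bar}. That is, each lift is a wedge of spheres, and each sphere appears at some level and is possibly coned off at a later one.

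Suppose that the next generator has degree $d+1$ and level $j$. Its boundary is homologous to a sum of some of the $d$-spheres present at level $j$. Attach a cell along the sum of their inclusions. The part of the wedge involved has cells only in dimensions $d$ and $d+1$, so it is described by an integer matrix. The columns of this matrix are standard basis vectors, together with one column of zeros and ones. Hence all its minors are $0$ or $\pm1$. The pivots in its filtered Gaussian elimination are ratios of minors, so they are $\pm1$. The new lift can therefore be put in normal form.

Let $E(i,-)$ be the lift obtained after all generators with first coordinate at most $i$ have been added. A sequence of maps involves no coherence conditions, so $R[E]\simeq T$. Since $E(0,0)$ is a wedge of spheres, the class of $t(1)$ is spherical.
\end{proof}

\section{Knots with a prescribed complex}
\subsection{Clasping}
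We begin with a local modification of links.

\begin{lemma}\label{lem:clasp}
Let $L_1,L_2$ be distinct components of a link $L\subset Y$. There are a link $L^+$, differing from $L$ only in $L_2$, and a $(-1)$-framed unlink $c=c_1\cup c_2\cup c_3$ such that the following hold.
\begin{enumerate}
\item The $c_j$ are null-homologous in $Y\setminus L^+$, and blowing them down gives $L$.
\item If $L_1$ or $L_2^+$ is deleted, then $c$ is split from the rest of the link.
\item For every sublink containing both components, each map on $\CFL$ induced by the handles $c$ is homotopic to one with entries in $(u_1,v_1,u_2,v_2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $B=\nu\cup\kappa$ be the plat closure of the pure $4$-braid
\[\sigma_2^{2}\,\sigma_3^{2\epsilon}\,\sigma_2^{-2}\,\sigma_3^{2\epsilon}\,\sigma_2^{2}\,\sigma_3^{2\epsilon}\,\sigma_2^{-2}.\]
Here $\kappa$ consists of strands $3$ and $4$, and $\epsilon=\pm1$ is chosen to make its self-crossings positive. Let the $c_j$ encircle these two strands at the three factors $\sigma_3^{2\epsilon}$. Blowing down removes those factors and leaves the trivial braid.

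Form the connected sum of $L$ and $B$ along $L_1$ and strand $1$. Then join the top of $\kappa$ to $L_2$ by a band. This is $L^+$, and (1) is clear. If $L_1$ is deleted, the circles slide off the bottom of $\kappa$. If $L_2^+$ is deleted, they encircle nothing. This proves (2).

The link $B$ bounds a linear plumbing of seven Hopf bands. Its symmetrized Seifert matrix is tridiagonal, with diagonal entries $\pm2$ and neighboring entries $\pm1$. So its signature is the sum of the signs on the diagonal. The four signs from $\sigma_2$ cancel and the three from $\sigma_3$ agree. As changing positive crossings unlinks $B$, we get $\sigma(B)=-3$.

Since $B$ is a two-bridge link, $\widehat{\mathit{HFL}}(B)$ is supported where the Maslov grading minus the total Alexander grading is $(\sigma-1)/2=-2$ \cite[Theorem 1.3]{OSlink}. For the unlink this difference is $0$ or $-1$. The handle maps preserve Alexander gradings and do not raise the Maslov grading, so they vanish on $\widehat{\mathit{HFL}}$. Between reduced models of $\CFL$, they therefore have entries in the ideal of the four variables of $B$.

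After the blow-down, splitting $\kappa$ off along the band and capping it with a disk is isotopic to the product concordance. The band misses $c$, so the splitting may be done before the handles are attached. By functoriality \cite{Zlink}, the map in (3) factors through the handle map of the connected sum with $B$, where $\kappa$ carries the variables $u_2,v_2$. The K\"unneth equivalence is itself a link cobordism map \cite{Zsum}. So this handle map is the identity tensored with the map for $B$, which proves (3).
\end{proof}

Fix a datum and a set $\Gamma$ of pairs of components of $K\cup J$. Call $S$ \emph{free} if $K\cup J_S$ contains no pair from $\Gamma$, and let $X_\Gamma$ be the sum of the $X_S$ with $S$ free. Call a complex $T$ \emph{admissible} if it is acyclic, or if it is torsion and no pair in $\Gamma$ contains $K$.

\begin{proposition}\label{prop:clasp}
Let $\phi\colon X/X_\Gamma\to T$ be a map of any bidegree to an admissible complex. There are a datum $(Y,K^+,J^+)$ and an unlink as in Theorem~\ref{thm:surgery}(4) with the following properties.
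\begin{enumerate}
\item For free $S$, the link $K^+\cup J_S^+$ is isotopic to $K\cup J_S$, and $\psi_{\mathbf 0}\colon X_S^+\to X_S$ is an equivalence. So is $\psi_{\mathbf 0}\colon X^+_\Gamma\to X_\Gamma$.
\item The map $\phi\psi_\bk\colon X^+/X^+_\Gamma\to T$ is null-homotopic for every $\bk$.
\end{enumerate}
\end{proposition}
\begin{proof}
A \emph{round} consists of applying Lemma~\ref{lem:clasp} once to each pair in $\Gamma$. Let $X^{(n)}$ be the complex after $n$ rounds. For free $S$, the handles are blow-ups away from $K\cup J_S$ by Lemma~\ref{lem:clasp}(2). This proves (1) for every $n$.

Let $Z_n=\bigoplus_\bk X^{(n)}/X^{(n)}_\Gamma$, where $\bk$ labels all circles of the first $n$ rounds. Shift each summand so that $\psi_\bk$ preserves gradings. The handle maps give a tower $\dots\to Z_1\to Z_0$. It is enough to show that $\varinjlim\Hom(Z_n,T)=0$ in every bidegree.

The tower has a finite filtration whose quotients are the towers $\bigoplus_\bk A_S^{(n)}$ with $S$ not free. Direct limits are exact, so we may treat one $S$ at a time. By Lemma~\ref{lem:clasp}(3), the map from stage $n+r$ to stage $n$ is homotopic to one with entries in $\fa^r$. Here $\fa$ is the ideal of Observation~\ref{obs:ghost}, with $U$ and $V$ added only if some pair contains $K$. By that observation, any map from stage $n$ to $T$ dies for large $r$.
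\end{proof}

\begin{corollary}\label{cor:lift}
Let $e\colon C\to H$ have an admissible cone. Let $p\colon X\to H$ and $g\colon X_\Gamma\to C$ satisfy $eg\simeq p|_{X_\Gamma}$. The new datum can be chosen so that every $p\psi_\bk$ lifts to a map $g_\bk\colon X^+\to C$ that restricts to $g\psi_\bk$ on $X_\Gamma^+$. If $g$ has a right inverse, then so does $g_{\mathbf 0}$.
\end{corollary}
\begin{proof}
The given maps induce $\phi\colon X/X_\Gamma\to\Cone(e)$, and $\phi\psi_\bk$ is the obstruction to finding $g_\bk$. The last claim follows from Proposition~\ref{prop:clasp}(1).
\end{proof}

Everything here splits over $\Spinc(Y')$, and any sufficiently large number of rounds works. So finitely many such problems can be solved at once.

\subsection{Names of cobordisms}
Suppose that the components of $J$ are partitioned into sets called \emph{ports}. For a set $S$ of ports, write $X(S)$ and $D_\fs(S)$ for the complexes attached to their union. Fix $N\ge1$ and let $R_N=R/(UV)^N$.

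\begin{definition}
A \emph{block} is a datum with ports such that $\CFK(Y',K,\ft)\simeq R$, after a grading shift, for each $\ft\in\Spinc(Y')$. A \emph{model} for the block in $\ft$ is a cube $M(S)$ with top vertex $R$, together with maps of cubes
\[M\xrightarrow{\ \lambda\ }X\xrightarrow{\ \mu\ }M\otimes R_N,\]
where $X$ is taken in the structure $\ft$. We require that $\lambda$ is the identity at the top and that $\mu\lambda$ is homotopic to the quotient map.
\end{definition}

The blocks we need are named below.
\begin{enumerate}
\item A \emph{monomial block} has one port and top $\RP$. Its model is the inclusion $fR\to R$, where $f=U$ in one $\Spinc$ structure and $f=V$ in the other.
\item An \emph{inverse block} has one port and top $\RP$. Its model is the map $\fib(R\to f^{-1}R)\to R$, with the same two values of $f$.
\item A \emph{triangle block} has three ports and top $S^3$. Its model is $M(S)=R\otimes C_*(\Delta^S)$, where $\Delta^S$ is the face of a triangle spanned by $S$. So $M(\emptyset)=0$, and $M(S)\simeq R$ otherwise.
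\item A \emph{line block} has two ports $+,-$ and top $S^3$. Let $\R_S\subset\R$ be the union of $0$ and the rays named in $S$. Its model is $R$ tensored with the once desuspended reduced chains of the one-point compactification of $\R_S$. This is the pullback square of $0\to R\leftarrow0$.
\end{enumerate}
We call the first two kinds \emph{labelled}, with \emph{label} $f$. In both, $K$ generates $H_1(\RP)$.

\begin{lemma}\label{lem:square}
Consider a datum with two ports $J_1,J_2$, and a structure $\fs$ for which $D_\fs(\emptyset)\to D_\fs(1)$ is the inclusion $fR\to R$ for a monomial $f$. Suppose that all cobordism maps of $J_1$ into $D_\fs(1)$ have image in $fR$. Then the link can be changed, preserving $K\cup J_1$ and $K\cup J_2$ up to isotopy, so that
\[\Cone\big(D_\fs(\emptyset)\to D_\fs(1)\big)\longrightarrow\Cone\big(D_\fs(2)\to D_\fs(1,2)\big)\]
has a left inverse.
\end{lemma}
\begin{proof}
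Let $\Gamma$ consist of all pairs with one component in each port. Then $X_\Gamma/X(2)=X(1)/X(\emptyset)$. By hypothesis, projecting $X(1)$ to $D_\fs(1)=R$ and then to $R/f$ defines a map $r\colon X_\Gamma/X(2)\to R/f$. It is an equivalence on the first cone in the statement.

The obstruction to extending $r$ over $X/X(2)$ is a map from $X/X_\Gamma$ to a shift of the torsion complex $R/f$. By Proposition~\ref{prop:clasp}, we can arrange that $r\psi_{\mathbf 0}$ extends over $X^+/X^+(2)$. Restricting the extension to the second cone gives the left inverse.
\end{proof}

\begin{lemma}\label{lem:blocks}
Blocks of all four kinds exist for every $N$.
\end{lemma}
\begin{proof}
First, for each of the four models, a map of cubes $M\to M\otimes R_N$ is determined up to homotopy by its top component. For $fR\to R$, such a map is a pair of scalars that must agree, and parity rules out homotopies. The inverse model reduces to this one by taking cones. The triangle model is zero at $\emptyset$ and constant elsewhere, and the line model is a pullback square with zero sides. So it suffices to construct $\lambda$ and $\mu$ with the correct top components.

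Let $\Pi$ be the $+1$ surgery on the right-handed trefoil. It is an L-space with $d(\Pi)=-2$. Hence every map induced by a negative definite cobordism $\#^N\Pi\to S^3$ with diagonal intersection form is divisible by $(UV)^N$.

\smallskip
\emph{Monomial block.} Let $Y$ be the $+2$ surgery on the right-handed trefoil, and let $K$ be a meridian of the trefoil. The dual knot of an L-space surgery with coefficient at least twice the genus is Floer simple \cite{Hed,Ras2}. So $\CFK(Y,K)$ has rank one in each $\Spinc$ structure. Let $J$ be a $(-1)$-framed crossing circle that unknots the trefoil. The top is $\RP$, and $K$ becomes a core.

One correction term of $Y$ equals the corresponding one of $\RP$, and the other is smaller by $2$ \cite{NW}. The two basepoints of $K$ determine different $\Spinc$ structures. It follows that the cobordism maps are multiplication by $f\cdot(UV)^{k(k+1)/2}$, with $f=U$ in one structure and $f=V$ in the other. Let $\lambda$ include the summand $k=0$. Let $\mu$ be the sum of all these maps, regarded as maps to $fR$.

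\smallskip
\emph{Triangle block.} Take $N$ split copies of the Borromean rings with all framings $+1$. Surgery gives $\#^N\Pi$. Let $J$ be the dual link, so that the top is $S^3$, and let $K$ be a split unknot. Each port consists of one component from every copy.

For $S\neq\emptyset$, the cobordism $W_S$ is a blow-up of $S^3\times[0,1]$. If all Chern numbers of $\fs$ are $1$, then $D_\fs$ is constant on the nonempty sets, which gives $\lambda$. The map $X(\emptyset)\to R$ is divisible by $(UV)^N$, which gives $\mu$.

\smallskip
\emph{Line block.} Let $\Lambda$ be a split link of $N$ left-handed trefoils with framing $-1$. Apply Lemma~\ref{lem:square} in $S^3$, with $K$ a split unknot, both ports copies of $\Lambda$, and $f=(UV)^N$. Turn the resulting cobordism around. This gives a block with top $S^3$ whose two intermediate manifolds are $\#^N\Pi$. The maps $X(\pm)\to R$ are divisible by $(UV)^N$, so $\mu$ exists by the universal property of the pullback.

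For the square $D$ of this block, the dual of Lemma~\ref{lem:square} says that
\[\fib\big(D(\emptyset)\to D(+)\big)\longrightarrow\fib\big(D(-)\to R\big)\]
has a right inverse. So the boundary of $1\in R$ in the second fiber lifts to the first. Such a lift is the same as a map of squares $M\to D$ that is the identity at the top.

\smallskip
\emph{Inverse block.} Apply Lemma~\ref{lem:square} with the monomial block as the first port and a split copy of $\Lambda$ as the second. Do so for both values of $f$. Our block is the cobordism of the second port, starting from $\RP$, turned around. Its top is $-\RP\cong\RP$.

The map $D_\fs(1)^*\to D_\fs(\emptyset)^*$ is $R\to f^{-1}R$. By the dual of the lemma, the map from its fiber to $R$ lifts to $D_\fs(1,2)^*$. This gives $\lambda$. Now follow any cobordism map of the block by $R\to f^{-1}R$. Going around the square the other way shows that the composite ends with the dual of a cobordism map of $\Lambda$. So it is divisible by $(UV)^N$, which gives $\mu$.
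\end{proof}

\subsection{Knots in connected sums of $\RP$}
The goal of this subsection is a version of Theorem~\ref{thm:main} in one $\Spinc$ structure of $\#^m\RP$. For a knot $K$ in an L-space, let $\cC(K,\ft)$ be its complex in the structure $\ft$, shifted so as to be knot-like. Identify $\RP$ with the $+2$ surgery on the unknot, and $\Spinc(\#^m\RP)$ with $(\Z/2\Z)^m$.

\begin{proposition}\label{prop:rp3}
Let $C\le R$ be planar and knot-like, and let $\ell\ge1$. There are an even number $m$, a knot $K_1\subset\#^m\RP$ that is homologically nontrivial in every summand, and a vector $\varepsilon^0\in(\Z/2\Z)^m$ with exactly $m/2$ ones, such that
\begin{enumerate}
\item $\cC(K_1,\varepsilon)\le R$ for all $\varepsilon$,
\item $\cC(K_1,\varepsilon)\le C$ if $\varepsilon$ and $\varepsilon^0$ differ in fewer than $2\ell$ places, and
\item $C$ is a direct summand of $\cC(K_1,\varepsilon^0)$.
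\end{enumerate}
\end{proposition}

Consider a connected sum of blocks. By Theorem~\ref{thm:surgery}(3), the tensor product $M$ of their models is a model for it. For a simplicial complex $\cK$ on the set of all ports, put
\[M_\cK=\hocolim_{S\in\cK}M(S).\]
This is a variant of the polyhedral product \cite{BBCG}. It comes with a map to the top vertex $R$.

Let $P$ be the set of ports of the labelled blocks, and let $M_P$ be the tensor product of their models. A \emph{template} is a contravariant functor $G$ from subsets of $P$ to spectra. Write $\langle G\rangle$ for the homotopy colimit of $M_P$ weighted by $G$, that is, the derived tensor product of $C_*(G)$ and $M_P$ over the poset of subsets. The functor $G\mapsto\langle G\rangle$ is exact, and it sends the constant template $\Sph$ to $R$.

\begin{lemma}\label{lem:template}
For every map of templates $G\to\Sph$, one can add triangle and line blocks and choose a flag complex $\cK$ so that $M_\cK\simeq\langle G\rangle$ over $R$, for all values of the labels.
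\end{lemma}
\begin{proof}
After $d-1$ suspensions, $G$ is a decreasing family of based subcomplexes $Z_S$ of a finite simplicial complex $Z_\emptyset$. The map to $\Sph$ is then a map $\pi\colon Z_\emptyset\to S^{d-1}\subset\R^d$. Subdivide so that $\pi$ sends each simplex into some open coordinate hemisphere, and let $n$ be the number of vertices. The cone on $Z_S$ is the cubical complex
\[\widehat Z_S=\bigcup_{\tau\in Z_S}[0,1]^\tau\subset[0,1]^n,\]
and $Z_S$ is the part of it where some coordinate equals $1$.

For a cube $\sigma\subset Z_\emptyset$, let $O(\sigma)\subset\R^d$ be the cone spanned by those vectors $\pm e_k$ that have positive inner product with all of $\pi(\sigma)$. It is nonzero, and it grows when $\sigma$ shrinks. Put
\[\Omega_S=\big(\widehat Z_S\times\{0\}\big)\ \cup\bigcup_{\sigma\subset Z_S}\sigma\times O(\sigma).\]
The one-point compactification of $\Omega_S$ is the mapping cone of the projection $Z'_S\to\widehat Z_S$, where $Z_S'=\bigcup_{\sigma\subset Z_S}\sigma\times(O(\sigma)\cap S^{d-1})$. The projection $Z'_S\to Z_S$ has simplices as fibers, so it is a homotopy equivalence. The projection $Z'_S\to S^{d-1}$ is never antipodal to $\pi$, so it is homotopic to $\pi$. Thus the compactification of $\Omega_S\to\R^d$ is the $d$-fold suspension of $G(S)\to\Sph$, naturally in $S$.

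Add $n$ triangle blocks and $d$ line blocks, and regard $[0,1]$ as an edge of the triangle. Each cell $\omega$ of $[0,1]^n\times\R^d$ is a product of faces $\Delta^{S'}$ and points or rays $\R_{S''}$. So it is named by a set $Q(\omega)$ of new ports. Let $\cK$ consist of all subsets of the sets $S\cup Q(\omega)$ with $\omega\subset\Omega_S$. For fixed $S\subset P$, the colimit over the new ports is the $d$-fold desuspension of the compactification of $\Omega_S$. Hence $M_\cK\simeq\langle G\rangle$.

It remains to make $\cK$ flag, which we do as in the usual splitting of long Boolean clauses. Describe $\cK$ by a list of nonempty forbidden sets. Write one of them as a union $I=I_1\cup I_2\cup I_3$. Add a triangle block with ports $r_1,r_2,r_3$, and forbid the three sets $I_j\cup\{r_j\}$ in place of $I$. Over a set $S$ of old ports, the colimit in the new ones is the simplex on $\{j: I_j\not\subset S\}$. This is empty if $I\subset S$ and contractible otherwise. So $M_\cK$ does not change.

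If $|I|\ge3$, take two singletons and the rest of $I$. If $|I|=1$, take $I_j=I$ for all $j$. After finitely many steps, all forbidden sets have two elements.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rp3}]
Choose a local map $e\colon C\to R$. By passing to a homogeneous component and adding an even constant to $h$, we may assume that it preserves $h$. Then $T=\Cone(e)$ is planar and acyclic, and $C=\fib(t)$ for the inclusion $t\colon R\to T$. Choose $N$ so that $(UV)^N$ is null-homotopic on $T$. By Observation~\ref{obs:cells}, $t$ comes from a map $\Sph(0,0)\to E$. Choose $k\ge1$ so that the cells of $E$ lie in $[-k,k]^2$.

Take $2\ell$ \emph{groups} of blocks, each consisting of $2k$ monomial and $2k$ inverse blocks. Thus $m=8k\ell$. In each group, declare the \emph{correct} label to be $U$ for half of the blocks of each kind and $V$ for the others. Let $\varepsilon^0$ be the $\Spinc$ structure in which all labels are correct. It has $m/2$ ones.

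\smallskip
\emph{The template.} For a single port, let $y\to\Sph$ be the template that equals $\Sph$ at $\emptyset$ and vanishes at the port, so that $\langle y\rangle=M(\emptyset)$. To a monomial block assign the arrow $y\to\Sph$. To an inverse block assign the arrow $\Sph\to\Cone(y\to\Sph)$. Under $\langle-\rangle$ these become $fR\to R$ and $R\to f^{-1}R$.

Form the external product of the $4k$ arrows of a group $\gamma$. Traversing the arrows with correct label $U$ one at a time, monomial blocks first, gives a chain of length $2k$. The same holds for $V$. Together the two chains give a diagram of templates $G_\gamma(i,j)$ indexed by $[-k,k]^2$, with $G_\gamma(0,0)=\Sph$. If the labels in $\gamma$ are correct, then $\langle G_\gamma(i,j)\rangle=U^iV^jR$ and the maps are the inclusions.

Bifiltered spectra with cells in $[-k,k]^2$ are freely generated, under cones and desuspensions, by the diagram of the $\Sph(i,j)$. So $\Sph(i,j)\mapsto G_\gamma(i,j)$ extends to an exact functor $\Phi_\gamma$. If $\gamma$ is correctly labelled, then $\langle-\rangle$ takes $\Sph\to\Phi_\gamma(E)$ to $t$. Apply Lemma~\ref{lem:template} to
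\[G=\fib\Big(\Sph\to\bigoplus_\gamma\Phi_\gamma(E)\Big).\]
If fewer than $2\ell$ labels are wrong, some group is entirely correct. Projecting to that group gives a map $\rho\colon M_\cK\to C$ over $R$. If all labels are correct, the diagonal $T\to T^{\oplus2\ell}$ gives a right inverse of $\rho$.

\smallskip
\emph{From the model to the surgery complex.} Take the connected sum of all the blocks. Its top is $\#^m\RP$, and $X\simeq R$ in each $\Spinc$ structure. Let $\Gamma$ consist of all pairs of components whose ports form a forbidden set of $\cK$. Since $X(S)\cap X(S')=X(S\cap S')$, we have $X_\Gamma=\hocolim_{S\in\cK}X(S)$. So the models give maps
\[M_\cK\xrightarrow{\ \lambda\ }X_\Gamma\xrightarrow{\ \mu\ }M_\cK\otimes R_N.\]
The map $\rho$ amounts to a null-homotopy of $M_\cK\to R\to T$. Tensor it with $R_N$, precompose with $\mu$, and follow with a left inverse of $T\to T\otimes R_N$. We obtain a null-homotopy of $X_\Gamma\to R\to T$ that restricts along $\lambda$ to the original one. In other words, we obtain $g\colon X_\Gamma\to C$ over $R$ with $g\lambda\simeq\rho$.

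\smallskip
\emph{Clasping twice.} Apply Corollary~\ref{cor:lift} to $e$ and $g$, in all structures $\varepsilon$ with fewer than $2\ell$ wrong labels. Let $Y''$ be the top of the new datum and let $c$ be its unlink. Each $\psi_\bk$ lifts to $C$, and at $\varepsilon^0$ the lift of $\psi_{\mathbf 0}$ has a right inverse.

Now $(Y'',K,c)$ is itself a datum with top $\#^m\RP$, and its cobordism maps are the $\psi_\bk$. Let $\Gamma'$ consist of all pairs containing $K$, so that only $\emptyset$ is free. The lifts just found form a map $X_{\Gamma'}=X_\emptyset\to C$ over $R$ for this datum. Apply Corollary~\ref{cor:lift} again, always taking $K$ to be the component that Lemma~\ref{lem:clasp} modifies. The top manifold is unchanged, and $K$ is replaced by a homotopic knot $K_1$. The new map $\psi_{\mathbf 0}$ proves (1), its lifts prove (2), and the right inverse proves (3).
\end{proof}

\subsection{Knots in $S^3$}
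Let $(Y,K,J)$ be a datum in which $Y$ and $Y'$ are L-spaces, and write $K'$ for the copy of $K$ in $Y'$. Each $F_\fs$ is a local map
\begin{equation}\label{eq:depth}
U^aV^b\,\cC(K,\fs|_Y)\longrightarrow\cC(K',\fs|_{Y'})
\end{equation}
for integers $a,b\ge0$, which we call the \emph{depths} of $\fs$. They are the exponents by which $\fs$ and $\fs-\mathrm{PD}[\Sigma]$ act on $\mathit{HF}^-$. So they add under composition and depend only on the class of $K$ in $H_1(Y\setminus J)$.

\begin{lemma}\label{lem:transfer}
Let $C$ be knot-like.
\begin{enumerate}
\item After an isotopy of $K$ in $Y$ that preserves its class in $H_1(Y\setminus J)$, the following holds for each $\ft\in\Spinc(Y')$. Suppose that $U^aV^b\cC(K,\fs|_Y)\le C$ for all $\fs$ extending $\ft$. Then $\cC(K',\ft)\le C$. If moreover $C$ is a summand of $\cC(K,\fs|_Y)$ for one such $\fs$ with $a=b=0$, then $C$ is a summand of $\cC(K',\ft)$.
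\item After a similar isotopy of $K'$ in $Y'$, the following holds for each $\ft\in\Spinc(Y)$. Suppose that $U^aV^bC\le\cC(K',\fs|_{Y'})$ for all $\fs$ extending $\ft$, and that $C$ is a summand of $\cC(K',\fs|_{Y'})$ for one such $\fs$ with $a=b=0$. Then $C$ is a summand of $\cC(K,\ft)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), let $\Gamma$ consist of all pairs containing $K$, so that $X_\Gamma=X_\emptyset$. The given local maps form a map $g\colon X_\Gamma\to C$. On the distinguished summand, if there is one, we use the projection to $C$. Let $H=(\fm^n)^*$ for large $n$. Observation~\ref{obs:stair} provides local maps $e\colon C\to H$ and $p\colon\cC(K',\ft)\to H$, and shows that $eg\simeq p$ on each summand of $X_\Gamma$. Apply Corollary~\ref{cor:lift}, modifying only $K$. The lift $g_{\mathbf 0}$ is local because $p\psi_{\mathbf 0}$ is.

Part (2) is part (1) for $C^*$ and the cobordism turned around.
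\end{proof}

We apply this lemma to lens spaces. Let $S_n$ be the $n$-surgery on the unknot, for $n>0$. Reversing its trace gives a negative definite cobordism $S_n\to S^3$. For $s\in\Z$, the structure with Chern number $2s-n$ restricts to $[s]\in\Z/n\Z=\Spinc(S_n)$, and conjugation sends $[s]$ to $[-s]$. We have $d(S_n,[s])=((2s-n)^2-n)/4n$ for $0\le s\le n$ \cite{OSabs}. So the exponent $\delta_n(s)$ by which this structure acts on $\mathit{HF}^-$ satisfies
\[\delta_n(s)=0\ \text{ for }0\le s\le n,\qquad\delta_n(s)=\delta_n(n-s)\ge-s,\qquad\delta_1(-1)=1.\]

If $n=n_1+\dots+n_r$, handle slides factor the cobordism $\#_iS_{n_i}\to S^3$ through $S_n\to S^3$. The generator of $H_2$ of the second factor is the sum of the $r$ standard generators. Call the first factor
\[W(n_1,\dots,n_r)\colon\#_iS_{n_i}\to S_n.\]
Suppose that a knot has linking numbers $\eta_i$ with the $r$ unknots, where $\sum\eta_i=0$. Then it is null-homologous in $S_n$. For fixed $0\le s\le n$, the structures on $W(n_1,\dots,n_r)$ extending $[s]$ correspond to the integer tuples $(s_i)$ with sum $s$. With a suitable sign convention for the $\eta_i$, their depths are
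\[a=\sum_i\delta_{n_i}(s_i),\qquad b=\sum_i\delta_{n_i}(s_i+\eta_i).\]

\begin{proof}[Proof of Theorem \ref{thm:main}]
The condition is necessary because $\CFK(K)$ is symmetric. Assume that it holds. By Observation~\ref{obs:stair}, $C\otimes\fm^n\le R$ for large $n$. Since $\fm^n$ has odd rank, $R$ is a summand of $\fm^n\otimes(\fm^n)^*$. So if $C\otimes\fm^n$ is a summand for some knot, then $C$ is a summand for its connected sum with the mirror of $T_{2,2n+1}$. We may therefore assume that $C\le R$.

Choose $\ell\ge1$ with $\fm^\ell\le C$, and take $K_1$ and $\varepsilon^0$ from Proposition~\ref{prop:rp3}. We move the knot along the cobordisms
\[\#^m\RP\longrightarrow S_{3m}\longleftarrow S_m\longrightarrow S^3.\]

\smallskip
\emph{Step 1.} Use $W(2,\dots,2,1,\dots,1)$, with $m$ entries of each kind. The linking numbers of $K_1$ with the first $m$ unknots are odd. Position it so that $\eta_i=1$ where $\varepsilon^0_i=0$, so that $\eta_i=-1$ where $\varepsilon_i^0=1$, and so that it does not link the last $m$ unknots. Then $\sum\eta_i=0$.

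Consider a tuple $(s_1,\dots,s_m,k_1,\dots,k_m)$ with sum $s\in[0,m/2]$. Put $j_i=\min(s_i,s_i+\eta_i)$. Then $s_i\equiv\varepsilon_i^0\pmod 2$ exactly when $j_i$ is even, and
\[\sum j_i+\sum k_i=s-m/2\le0.\]
The negative numbers among the $j_i$ and $k_i$ have total absolute value at most $a+b$. Hence so do the positive ones, and at most $2(a+b)$ of the $j_i$ are nonzero.

If $a+b<\ell$, the hypothesis of Lemma~\ref{lem:transfer}(1) holds for this tuple by Proposition~\ref{prop:rp3}(2). If $a+b\ge\ell$, it holds by Proposition~\ref{prop:rp3}(1), since $U^aV^bR\le\fm^\ell\le C$. The tuple with all $j_i=k_i=0$ has sum $m/2$ and depths zero, and it restricts to $\varepsilon^0$. So we obtain a null-homologous knot $K_2\subset S_{3m}$ with
\begin{equation}\label{eq:upper}
\cC(K_2,[s])\le C\quad\text{for }0\le s\le m/2,
\end{equation}
and $C$ is a summand of $\cC(K_2,[m/2])$.

Now apply \eqref{eq:depth} to tuples with all $j_i=0$. Taking $k_i\in\{0,1\}$ reaches each $s\in[m/2,3m/2]$ with depths zero. Taking $k_i\in\{-1,0\}$ reaches each $s\in[0,m/2]$ with depths $m/2-s$. The complexes $\cC(K_2,[s])$ and $\cC(K_2,[-s])$ are conjugate, and $C$ is locally equivalent to its conjugate. Therefore
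\begin{equation}\label{eq:lower}
(UV)^{\max(0,\ m/2-s,\ s-5m/2)}\,C\le\cC(K_2,[s])\quad\text{for }0\le s\le3m.
\end{equation}

\smallskip
\emph{Step 2.} Use $W(m,1,\dots,1)\colon S_m\to S_{3m}$, with $2m$ ones. Position $K_2$ so that all linking numbers vanish. A structure extending $[m/2]\in\Spinc(S_m)$ is a tuple $(s_0,k_1,\dots,k_{2m})$ with $s_0\equiv m/2\pmod m$ and sum $s\in[0,3m]$. Its two depths agree.

If $s_0<0$, then $a\ge\delta_m(s_0)\ge m/2$. Otherwise $a\ge-\sum k_i=s_0-s$. In both cases $a\ge m/2-s$, and by symmetry $a\ge s-5m/2$. So \eqref{eq:lower} gives the hypothesis of Lemma~\ref{lem:transfer}(2), with distinguished tuple $(m/2,0,\dots,0)$. We obtain a null-homologous knot $K_3\subset S_m$ such that $C$ is a summand of $\cC(K_3,[m/2])$.

The tuples $(s,0,\dots,0)$ and \eqref{eq:upper} show that $\cC(K_3,[s])\le C$ for $0\le s\le m/2$. By conjugation, this holds for all $s$.

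\smallskip
\emph{Step 3.} Apply Lemma~\ref{lem:transfer}(1) to $K_3$ and $S_m\to S^3$, with linking number zero. Its hypothesis holds for every $\fs$ by Step 2, and the structure $s=m/2$ has depths zero. We obtain $K\subset S^3$ with $\CFK(K)\simeq C\oplus A$. Since $\CFK(K)$ and $C$ are knot-like, $A$ is acyclic.
\end{proof}

\subsection{Complexes that are not planar}
The construction gives no useful control of $A$, so it does not bound the genus or the width of $K$. It also says nothing about complexes without a planar representative. Such knot-like complexes exist algebraically; Popovi\'c calls them essentially infinite \cite{Plink}. Planarity enters our proof only through Observation~\ref{obs:cells}.

\begin{question}
Is every symmetric knot-like complex, planar or not, locally equivalent to the complex of a knot in $S^3$?
\end{question}

\section{Realization of staircases and local systems}
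\begin{proof}[Proof of Corollary \ref{cor:stair}]
A staircase is knot-like and planar, with $h$ taking two values. Sato's complexes are symmetric, knot-like, and given by finite bifiltered complexes. Theorem~\ref{thm:main} applies to both.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:acyclic}]
If $A_0$ is planar and acyclic, then $R\oplus A_0$ and its conjugate are both locally equivalent to $R$. So Theorem~\ref{thm:main} applies to $R\oplus A_0$. The special shape has differential
\[\partial c=Ud+Vb,\quad\partial b=U^2a+UVe,\quad\partial d=V^2e+UVa,\quad\partial a=Vf,\quad\partial e=Uf.\]
It is acyclic. It is planar because, up to a constant, we may take $h(c)=3$, $h(b)=h(d)=2$, $h(a)=h(e)=1$ and $h(f)=0$.

For the last claim, let $a,b,c,d,e$ now denote copies of $\F^3$, and let $\theta$ be the unipotent Jordan block of size $3$. Define a planar complex by
\[\partial a=U^2b+V^2c+UVe,\qquad\partial b=V^2d,\qquad\partial c=U^2\theta d,\qquad\partial e=UV(1+\theta)d.\]
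Modulo $UV$, the generators $a,b,c,d$ span a direct summand $Q$. It is a $2\times2$ square with monodromy $\theta$. Tensor the whole complex with the Koszul complex of $(U^n,V^n)$. The result is planar and acyclic, so it is a summand of $\CFK(K)$ for some $K$. For large $n$, both $U^n$ and $V^n$ are null-homotopic on $Q$. Then $Q$ is a summand of $\CFK(K)/(UV)$.

A simultaneously simplified basis would split $\CFK(K)/(UV)$ into paths and cycles. A cycle that runs $k$ times around the square has as its monodromy a cyclic permutation, with minimal polynomial $x^k-1$. Over $\F$, its Jordan block for the eigenvalue $1$ has size a power of $2$. The decomposition into a standard complex and local systems is unique \cite{Plink}, so a block of size $3$ could not occur. Hence $K$ has no such basis.
\end{proof}

\end{document}
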